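# Slope-one homological stability for the diffeomorphism groups of $W_{g,1}$

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $n\ge3$ we prove that the homology of $B\mathrm{Diff}_\partial(D^{2n}\#(S^n\times S^n)^{\#g})$ stabilises with slope $1$ after inverting $2$, and with slope $2/3$ integrally. The first result proves a conjecture of Sierra. The second decides his "quantised stability" alternative.

## 1. Introduction

Fix $n\ge3$. Put $W_{g,1}=D^{2n}\#(S^n\times S^n)^{\#g}$ and $\mathcal M(W)=B\mathrm{Diff}_\partial(W)$. For a codimension zero embedding $V\subset W$, write
$$\mathcal H_d(W,V)=H_d(\mathcal M(W),\mathcal M(V);\mathbb Z).$$

### Previous results

To my knowledge, the best known vanishing ranges for the relative homology of $\mathcal M(W_{g-1,1})\to\mathcal M(W_{g,1})$ are the following.

| Coefficients | $n$ | Range | Source |
|---|---|---|---|
| $\mathbb Z$ | all | $2d\le g-2$ | Galatius–Randal-Williams [GRW] |
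| $\mathbb Z$ | $3,7$ | $3d\le 2g-1$ | Sierra [S, Theorem A(i)] |
| $\mathbb Z[\frac12]$ | odd, $\ne3,7$ | $3d\le 2g-4$ | [S, Theorem A(iii)] |
| $\mathbb Q$ | $3,7$ | $d<\frac{3n-6}{3n-5}g$ | [S, Theorem A(iv)] |
| $\mathbb Q$ | odd, $\ne3,7$ | $d<\frac{3n-6}{3n-5}(g-1)$ | [S, Theorem A(v)] |

Rational stability of slope $1$ was known in degrees bounded in terms of $n$, by Krannich [Kra]; see also [S, §4.4]. Sierra conjectured that the rational slope is at least $1$. For odd $n\neq3,7$ he showed that the optimal integral slope is either exactly $1/2$ or at least $2/3$, and left open which [S, Theorem B].

### New results

**Theorem 1.** *For all $n\ge3$ and $d\le g-1$, the group $\mathcal H_d(W_{g,1},W_{g-1,1})$ is annihilated by a power of $2$. Hence, for every $\mathbb Z[\frac12]$-module $\Bbbk$, the map*
$$H_d(B\mathrm{Diff}_\partial(W_{g-1,1});\Bbbk)\to H_d(B\mathrm{Diff}_\partial(W_{g,1});\Bbbk)$$
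*is surjective for $d\le g-1$ and an isomorphism for $d\le g-2$.*

**Theorem 2.** *For all $n\ge3$ and $3d\le 2g-3$, we have $\mathcal H_d(W_{g,1},W_{g-1,1})=0$. Hence the integral stabilisation map is surjective for $3d\le2g-3$ and an isomorphism for $3d\le 2g-6$.*

These theorems improve parts (ii)–(v) of [S, Theorem A] and remove the assumption that $n$ is odd. Theorem 1 proves Sierra's conjecture, and does so at every odd prime as well as rationally. Theorem 2 shows that the second alternative of [S, Theorem B] holds, with a better constant.

For $n=3,7$ at the prime $2$, Sierra's constant remains better than ours. We do not claim that the new slopes are optimal.

### Method and credits

We resolve moduli spaces by two kinds of systems of embedded $n$-discs, in analogy with the two kinds of arcs used for surfaces [RW]. The corresponding algebraic complexes are spherical (§2). We pass to embedded discs by adapting the methods of [GRW] (§§3–4). Our simplices are *unordered*, so a sign representation appears in the spectral sequence. Away from $2$ it kills the terms that would otherwise lower the slope (§5).

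Slope-one theorems for general linear groups with $2$ inverted were proved, using $E_\infty$-cells, by Kupers–Miller–Patzt [KMP] and Bernard–Miller–Sroka [BMS].

For Theorem 2 we deduce a vanishing line for $E_{2n}$-cells from the same resolutions (§6). We then use a Dyer–Lashof argument modelled on the treatment of $GL_n(\mathbb F_2)$ in [GKRW2]. See [Wang] for related results on $GL_n(\mathbb Z)$.

## 2. Two spherical complexes

### 2.1. Simplicial lemmas

A simplicial complex is *$m$-spherical* if it has dimension at most $m$ and its reduced integral homology vanishes below degree $m$. The empty complex is $(-1)$-spherical. A complex is *CM of dimension $m$* if the link of each simplex $\sigma$, including the empty one, is $(m-|\sigma|)$-spherical. Here $|\sigma|$ is the number of vertices. We write $*$ for the join of augmented oriented chains.

Let $K_0\subset K$ be a full subcomplex. A vertex outside $K_0$ is *bad*, and a nonempty simplex is bad if all its vertices are. Put $\mathrm{Lk}_0\sigma=K_0\cap\mathrm{Lk}\,\sigma$. For a bad simplex $\sigma$ and a cycle $z$ in $\mathrm{Lk}_0\sigma$, a *completion* of $\sigma*z$ is a cycle of $K$ of the form
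$$\pm\,\sigma*z+(\text{simplices with fewer than }|\sigma|\text{ bad vertices}).$$

**Lemma 2.1.** *Suppose that $\dim K\le m$ and that $\mathrm{Lk}_0\sigma$ is $(m-|\sigma|)$-spherical for all bad $\sigma$.*

*(a) $H_i(K,K_0)=0$ for $i<m$.*

*(b) Suppose also that $\sigma*z$ has a completion for every bad $\sigma$ and every $z$ in a generating set of $\tilde H_{m-|\sigma|}(\mathrm{Lk}_0\sigma)$. Then $\tilde H_i(K_0)\cong\tilde H_i(K)$ for $i<m$, and $\tilde H_m(K)$ is generated by $\tilde H_m(K_0)$ and these completions.*

*Proof.* Filter $C_*(K,K_0)$ by the number of bad vertices. The quotients are sums of the complexes $\sigma*\tilde C_*(\mathrm{Lk}_0\sigma)$, whose homology lies in degree $m$. This gives (a). In (b) the completions generate $H_m(K,K_0)$, and the long exact sequence gives the result. ∎

A simplicial map $\pi:\tilde K\to K$ is an *inflation* (a complete join, in the terminology of Hatcher and Wahl) if it is onto on vertices, and a set of vertices is a simplex exactly when it maps injectively onto a simplex.

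**Lemma 2.2.** *An inflation of a CM complex of dimension $m$ is CM of dimension $m$. The map $\pi_*$ on $\tilde H_m$ is split by any section of $\pi$. Its kernel is generated by cycles $([v]-[v'])*z$, where $\pi v=\pi v'$ and $z\in\tilde H_{m-1}(\mathrm{Lk}\,v)$.*

*Proof.* Choose a section $s$ and apply Lemma 2.1 to $s(K)\subset \tilde K$. For a bad simplex $\sigma=\{v_1,\dots,v_k\}$ we have $\mathrm{Lk}_0\sigma=s(\mathrm{Lk}\,\pi\sigma)$. A completion of $\sigma*z$ is
$$([v_1]-[s\pi v_1])*\dots*([v_k]-[s\pi v_k])*z.$$
Finally, links in $\tilde K$ are inflations of links in $K$. ∎

### 2.2. Isotropic partial bases

Let $\Lambda=0$ if $n$ is even, $\Lambda=\mathbb Z$ if $n=3,7$, and $\Lambda=2\mathbb Z$ otherwise. A *form* is a finitely generated free abelian group with a $(-1)^n$-symmetric pairing $\lambda$ and a function $q$ to $\mathbb Z/\Lambda$ satisfying
$$q(x+y)=q(x)+q(y)+\lambda(x,y),\qquad q(kx)=k^2q(x).$$
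A subgroup is *isotropic* if both $\lambda$ and $q$ vanish on it. Let $\mathsf H=\langle e,f\rangle$, with $\lambda(e,f)=1$ and $q(e)=q(f)=0$. We use two standard facts.

* **(W1)** The orthogonal complement of a copy of $\mathsf H^k$ in $\mathsf H^g$ is isomorphic to $\mathsf H^{g-k}$.
* **(W2)** A basis of an isotropic summand of $\mathsf H^g$ extends to a hyperbolic basis.

The first follows from the classification of unimodular forms by rank and signature or Arf invariant. For the second, choose dual vectors, correct them by elements of the summand, and apply (W1).

Call a form *admissible of genus $g$* if it is an orthogonal sum $V=\mathsf H^g\oplus U$ with $\lambda|_U=0$. Then $U$ is the radical of $\lambda$. We have $q|_U=0$ unless $\Lambda=2\mathbb Z$. In that case, any form that is unimodular modulo its radical and has $q\ne0$ on its radical is admissible: correct a symplectic basis by a radical vector.

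Let $L(V)$ be the complex of finite subsets of $V$ that span an isotropic subgroup and map injectively to a partial basis of $V/U$. The link of $\sigma$ is $L(\sigma^\perp)$, and $\sigma^\perp$ is admissible of genus $g-|\sigma|$.

**Proposition 2.3.** *Let $V$ be admissible of genus $g$. Then $L(V)$ is CM of dimension $g-1$. Its top homology is generated by the top homology of the subcomplexes $L(N)$, where $N\subset V$ and $N\cong\mathsf H^g$.*

*Proof.* We induct on $g$. The case $g=0$ is trivial, and the induction takes care of links of nonempty simplices.

*Step 1: $L(\mathsf H^g)$ is spherical if $\Lambda=0$ or $\mathbb Z$.* Let $T$ be the poset of nonzero isotropic subspaces of $\mathsf H^g\otimes\mathbb Q$, and map a simplex to its span. By the Solomon–Tits theorem, $T$ is a wedge of $(g-1)$-spheres and $T_{>E}$ is a wedge of $(g-\dim E-1)$-spheres. The preimage of $T_{\le E}$ is the complex of partial bases of $E\cap\mathsf H^g$, which is a wedge of $(\dim E-1)$-spheres by Maazen [M]. These are the hypotheses of Quillen's theorem [Q, Theorem 9.1], which shows that $L(\mathsf H^g)$ is $(g-1)$-spherical.

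*Step 2: $L(\mathsf H^g)$ is spherical if $\Lambda=2\mathbb Z$.* Let $L^{sp}$ be the complex obtained by ignoring $q$. It is CM by the case $\Lambda=\mathbb Z$. We apply Lemma 2.1 to $L(\mathsf H^g)\subset L^{sp}$.

A bad simplex $\sigma=\{v_1,\dots,v_k\}$ has $q(v_i)=1$ for all $i$. So $\sigma^\perp$ is admissible of genus $g-k$, and $\mathrm{Lk}_0\sigma=L(\sigma^\perp)$. By induction this is spherical, with top homology generated by cycles $z$ in $L(N)$ for $\mathsf H^{g-k}\cong N\subset\sigma^\perp$.

Extend the $v_i$ to a symplectic basis $v_i,w_i$ of $N^\perp\cong\mathsf H^k$. The Arf invariant is $\sum q(w_i)=0$. Replacing $(w_i,w_j)$ by $(w_i+v_j,w_j+v_i)$, for $i\ne j$, changes both $q(w_i)$ and $q(w_j)$. So we may arrange that all $q(w_i)=0$. Then
$$([v_1]-[w_1])*\dots*([v_k]-[w_k])*z\tag{1}$$
is a completion of $\sigma*z$. Thus $L(\mathsf H^g)$ is spherical. Moreover, $\tilde H_{g-1}(L^{sp})$ is generated by $\tilde H_{g-1}(L(\mathsf H^g))$ and the cycles (1).

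*Step 3: general $V=\mathsf H^g\oplus U$.* Projection makes $L(V)$ an inflation of $L(\mathsf H^g)$ if $q|_U=0$, and of $L^{sp}$ otherwise. Hence $L(V)$ is CM.

The claimed generators surject onto the top homology of the base. This is clear if $q|_U=0$. Otherwise choose $u\in U$ with $q(u)=1$. Then the cycle (1) lifts to the hyperbolic subform $\langle v_i+u,w_i\rangle_{i\le k}\oplus N$.

By Lemma 2.2 and induction, the kernel is generated by cycles $([a]-[a'])*z$, where $a'-a\in U$ and $z$ lies in $L(N)$ for some $\mathsf H^{g-1}\cong N\subset a^\perp$. Choose $b\in N^\perp$ with $\lambda(a,b)=1$. Adding a multiple of $a$, arrange $q(b)=0$. Then
$$([a]-[a'])*z=([a]-[b])*z-([a']-[b])*z,$$
and each term on the right lies in a copy of $\mathsf H^g$. ∎

### 2.3. The affine complex

Let $e\in M=\mathsf H^{g+1}$ be primitive and isotropic, and put $\phi=\lambda(e,-)$. Let $A_g\subset L(M)$ be the full subcomplex on the vertices with $\phi=1$. We will use the following observation.

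$(*)$ If $\sigma\in L(M)$ has a vertex $x$ with $\phi(x)=1$, then $\sigma\sqcup\{e\}$ is a partial basis.

Indeed, $\lambda(-,x)$ vanishes on $\sigma$ and equals $1$ on $e$.

**Proposition 2.4.** *$A_g$ is CM of dimension $g$.*

*Proof.* The map $y\mapsto y-x$ identifies the link of a vertex $x$ with $L(\langle e,x\rangle^\perp)\cong L(\mathsf H^g)$. So it suffices to show that $A_g$ is $g$-spherical. We induct on $g$, the case $g=0$ being clear.

Let $J\subset L(M)$ consist of the simplices $\sigma$ such that $\phi(\sigma)\subset\{0,1\}$ and $\sigma\sqcup\{e\}$ is a partial basis. Its full subcomplexes on $\phi=0$ and on $\phi=1$ are $L(e^\perp)$ and $A_g$.

*Step 1: $J$ is $g$-spherical.* Apply Lemma 2.1(a) to $L(e^\perp)\subset J$. For a bad simplex $\{x_1,\dots,x_k\}$, the complex $\mathrm{Lk}_0$ is the link of $\{x_i-x_1\}_{i\ge2}$ in $L(\langle e,x_1\rangle^\perp)$, which is $(g-k)$-spherical. Hence $\tilde H_i(L(e^\perp))\to\tilde H_i(J)$ is onto for $i<g$.

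By Proposition 2.3, the source is generated by the homology of subcomplexes $L(N)$ with $\mathsf H^g\cong N\subset e^\perp$. Each of these is coned off in $J$ by an isotropic vector $x\in N^\perp$ with $\phi(x)=1$. So the map is zero.

*Step 2: comparison with $A_g$.* We apply Lemma 2.1(b) to $A_g\subset J$. Let $\tau=\{a_1,\dots,a_k\}\in L(e^\perp)$ be bad, so $1\le k\le g$. Put $e'=e-\sum a_i$. Extend $a_1,\dots,a_k,e'$ to a hyperbolic basis, and let $b_i$ be the partner of $a_i$. Then $\phi(b_i)=1$.

On $N=\langle a_i,b_i\rangle_{i\le k}^\perp$ we have $\phi=\lambda(e',-)$. Thus $\mathrm{Lk}_0\tau$ is an inflation of the copy of $A_{g-k}$ in $N$, and is $(g-k)$-spherical. By Lemma 2.2 its top homology has two kinds of generators.

The first kind are cycles $z$ in that copy of $A_{g-k}$. For these,
$$([a_1]-[b_1])*\dots*([a_k]-[b_k])*z$$
is a completion of $\tau*z$. It lies in $J$ by $(*)$.

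The second kind are cycles $z=([x]-[x+u])*z'$, with $u\in\langle\tau\rangle$ and $z'$ in the link of $x$. By telescoping and relabelling we may take $u=a_1$. Put $y=x+a_2+\dots+a_k$ and consider the cycle
$$\partial[a_1,x,x+a_1]*\partial[y,a_2,\dots,a_k]*z',$$
omitting the middle factor if $k=1$. Each simplex of the join of the first two factors is a basis of $\langle\tau,x\rangle$ containing a vector with $\phi=1$. So the cycle lies in $J$. Its terms with $k$ bad vertices sum to $\pm\tau*z$, so it is a completion.

Therefore $\tilde H_i(A_g)\cong\tilde H_i(J)=0$ for $i<g$. ∎

## 3. Systems of discs

We smooth corners without comment. Diffeomorphisms in $\mathrm{Diff}_\partial$ agree with the identity to infinite order along the boundary. Likewise, neat embeddings are of product form to infinite order there. These conventions do not affect weak homotopy types.

We use the following results of Wall and Kosinski.

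* **Classification** [Wa1]. Let $W^{2n}$ be compact, oriented, stably parallelisable and $(n-1)$-connected, with nonempty $(n-2)$-connected boundary. Then $W$ is determined up to oriented diffeomorphism by its form $(H_n(W),\lambda,q)$. Here $q(x)\in\mathbb Z/\Lambda\cong\ker(\pi_{n-1}SO(n)\to\pi_{n-1}SO)$ classifies the normal bundle of an embedded sphere representing $x$.
* **Inertia** [Wa2], [Ko, Theorem 3.1]. Let $\Sigma$ be a homotopy sphere. If $(S^n\times S^n)^{\#\ell}\#\Sigma$ is oriented diffeomorphic to $(S^n\times S^n)^{\#\ell}$, then $\Sigma$ is standard.

Say that $W$ has *type $(g,b)$*, and *genus* $g$, if it is diffeomorphic to $W_{g,1}\natural(S^n\times D^n)^{\natural b}$. Among the manifolds above, these are the ones whose form is $\mathsf H^g\oplus\mathbb Z^b$ with $\mathbb Z^b$ isotropic.

A *framed disc* in such a $W$ is a neat embedding of $D^n$ with a normal framing. A *system* $\sigma$ is a finite family of disjoint framed discs whose classes form a partial basis of $H_n(W,\partial W)\cong H_n(W)^*$. Write $W\setminus\sigma$ for the complement of an open tubular neighbourhood.

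The manifold $W\setminus\sigma$ again satisfies the hypotheses of the classification. Indeed, $W$ is obtained from it by attaching $n$-handles, and there is an exact sequence
$$0\to H_n(W\setminus\sigma)\to H_n(W)\to\mathbb Z^{|\sigma|}\to H_{n-1}(W\setminus\sigma)\to0$$
whose middle map is onto. The boundary changes by surgeries on $(n-1)$-spheres, so it remains $(n-2)$-connected. The form of $W\setminus\sigma$ is the annihilator of the classes of $\sigma$.

Now let $\hat W=W_{\ell,1}$, and identify $H_n(\hat W,\partial\hat W)=H_n(\hat W)=\mathsf H^\ell$. Close up $\hat W$ with a copy of $D^{2n}$, and cap off each disc by an embedded disc in $D^{2n}$. This shows the following.

* For discs with disjoint boundaries, the intersection number is $\lambda([a],[a'])-\mathrm{lk}(\partial a,\partial a')$. Here $\mathrm{lk}$ is the intersection number of the caps.
* The obstruction to extending a normal framing of $\partial a$ over $a$ depends only on the framed boundary and on $q([a])$. If the framing extends over the cap, the obstruction vanishes exactly when $q([a])=0$.

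**Lemma 3.1.** *Let $a_1,\dots,a_r$ be pairwise transverse discs in $\hat W$ with disjoint boundaries. Fix $x\in\mathsf H^\ell$ and a framed $(n-1)$-sphere in $\partial\hat W$ disjoint from these boundaries. Suppose that the resulting framing obstruction and intersection numbers with the $a_i$ vanish. Then the sphere bounds a framed disc of class $x$ disjoint from all the $a_i$.*

*Proof.* By the Hurewicz theorem and Whitney's embedding theorem for simply connected targets, there is an embedded disc with this boundary and class. Remove its intersections with the $a_i$ by the Whitney trick. The Whitney arcs can avoid the finitely many other intersection points. The interiors of the Whitney discs can avoid all the $n$-discs, since $n+2<2n$. Finally extend the framing. ∎

**Lemma 3.2.** *Let $(a_i)$ and $(a_i')$ be systems in $\hat W$ with the same framed boundaries. Suppose that an isometry $\theta$ of $\mathsf H^\ell$ sends each $[a_i]$ to $[a_i']$. Then an element of $\mathrm{Diff}_\partial(\hat W)$ sends each $a_i$ to $a_i'$, respecting framings. It can be chosen to be the identity on given tubular neighbourhoods of those discs with $a_i=a_i'$, provided these miss the other discs.*

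*Proof.* Enlarge $(a_i)$ to a system whose classes form a basis. To add a disc in a given class, choose a boundary sphere with the required linking numbers, for example a connected sum of meridians. Then use the Whitney trick as above, and choose any framing of the resulting disc.

By Lemma 3.1 we can enlarge $(a_i')$ using the same framed boundaries and the classes $\theta[a_i]$. The complements of both enlarged systems have zero form, so they are $2n$-discs.

The framings give a diffeomorphism between regular neighbourhoods of $\partial\hat W\cup\bigcup a_i$ and of $\partial\hat W\cup\bigcup a_i'$, with all the required properties. The obstruction to extending it over the remaining $2n$-disc is a twisted sphere $\Sigma$. By construction, connected sum with $\Sigma$ does not change $\hat W\cup D^{2n}$. So $\Sigma$ is standard and the diffeomorphism extends. ∎

## 4. The resolutions

### 4.1. Definition

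In $W_{b,1}$ fix a system $\kappa$ of $b$ discs whose classes $u_1,\dots,u_b$ span an isotropic summand $U$. For example, take one cocore in each copy of $W_{1,1}$.

Away from a closed tubular neighbourhood of $\kappa$, fix an embedding $\iota:S^{n-1}\times\mathbb R^n\to\partial W_{b,1}$. We require it to be isotopic to the standard $S^{n-1}\times\mathrm{int}\,D^n\subset\partial(D^n\times D^n)$, so that the framed spheres $\iota(S^{n-1}\times t)$ have disjoint framed caps. We use two choices.

* **Case L.** These spheres have linking number zero with the boundary of each disc of $\kappa$.
* **Case A** ($b\ge1$). They have linking number one with the boundary of the first disc, and zero with the others.

Put
$$W=V_{g,b}=(W_{b,1}\setminus\kappa)\natural W_{g,1}\ \subset\ \hat W=W_{b+g,1},$$
forming the sum away from $\iota$ and $\kappa$. This manifold has type $(g,b)$.

Let $X_p=X_p(W)$ be the space, with the $C^\infty$ topology, of systems $(a_0,\dots,a_p)$ in $W$ such that $a_i$ has framed boundary $\iota(-,t_i)$ for some $t_i\in\mathbb R^n$. Let $F_p$ be the space of ordered configurations of $p+1$ points in $\mathbb R^n$. Recording the $t_i$ gives a map $X_p\to F_p$, which is a fibration by isotopy extension. Set $X_{-1}=F_{-1}=*$.

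Define a complex $\mathcal I$ and an integer $m$ as follows.

* In case L, let $\mathcal I=L(U^\perp)$ and $m=g-1$.
* In case A, let $\mathcal I$ be the full subcomplex of $L(\langle u_2,\dots,u_b\rangle^\perp)$ on the vertices with $\lambda(u_1,x)=1$, and let $m=g$. This is an inflation of $A_g$.

By §2, $\mathcal I$ is CM of dimension $m$. By §3 and $(*)$, a tuple of elements of $X_0$ lies in $X_p$ exactly when the discs are disjoint and their classes $x_0,\dots,x_p\in\mathsf H^{b+g}$ form a $p$-simplex of $\mathcal I$. By Lemma 3.1, $X_p$ is nonempty exactly when $p\le m$.

In case L the $u_j$ and $x_i$ form an isotropic partial basis. In case A, the vectors $u_1,x_0$ form a hyperbolic pair, and $u_2,\dots,u_b,x_1-x_0,\dots,x_p-x_0$ form an isotropic partial basis of its complement. Hence, for $\sigma\in X_p$,
$$W\setminus\sigma\text{ has type }\begin{cases}(m-p,\ b+p+1)&\text{in case L,}\\(m-p,\ b+p-1)&\text{in case A.}\end{cases}\tag{2}$$

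By (W1) and (W2), any two ordered $p$-simplices of $\mathcal I$ differ by an isometry fixing the $u_j$. So Lemma 3.2 shows that $\mathrm{Diff}_\partial(W)$ acts transitively on each fibre of $X_p\to F_p$.

Let $Y_p=Y_p(W)$ be the homotopy orbit space of $X_p$ under $\mathrm{Diff}_\partial(W)$, so that $Y_{-1}=\mathcal M(W)$. Isotopy extension and uniqueness of tubular neighbourhoods give fibre sequences
$$\mathcal M(W\setminus\sigma)\to Y_p\to F_p\qquad(0\le p\le m).\tag{3}$$

### 4.2. Acyclicity

For $Z=X$, $Y$ or $F$, let $\tilde C(Z)$ be the total complex of
$$C_j(Z_p)\otimes_{\mathfrak S_{p+1}}\mathrm{sgn}\qquad(p\ge-1).$$
This term has degree $p+j$. The differential combines the singular boundary with the alternating sum of the maps forgetting an entry. Let $C(Z)$ be the quotient with $p\ge0$.

The complex $\tilde C(F)$ is acyclic, since any cycle can be coned off by a distant point.

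**Proposition 4.1.** *$\tilde C(X)$ and $\tilde C(Y)$ have no homology in degrees $<m$.*

*Proof.* The space $X_0$ is second countable. By transversality we can therefore choose inductively a countable dense subset $\Omega\subset X_0$ of pairwise transverse discs with disjoint boundaries. Write $\pi$ for the map taking a disc to its class.

Let $S\subset X_0$ be a finite set of disjoint discs whose set of classes is a simplex $\rho$ of $\mathcal I$. We allow $S$ to be empty, and we allow repeated classes. Let $K_S$ be the complex whose simplices are the sets of disjoint discs in $\Omega$ that miss $S$ and map injectively to a simplex of $\mathrm{Lk}\,\rho$.

*Step 1: $\tilde H_i(K_S)=0$ for $i<m-|\rho|$.* We induct on $i\ge-1$, for all $S$ at once. Let $z$ be an $i$-cycle. Since $\mathcal I$ is CM, $\pi z$ bounds in a finite subcomplex $E\subset\mathrm{Lk}\,\rho$. We may assume that $E$ contains the image of the support of $z$.

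For each vertex $y$ of $E$ in turn, choose $s(y)\in\Omega$ of class $y$ that is disjoint from

* all discs of $S$, and
* all vertices of $z$, and all previously chosen discs, whose classes are orthogonal to $y$.

To do this, apply Lemma 3.1 to these discs together with $\kappa$. Push the result out of the tubular neighbourhood of $\kappa$, and approximate it by an element of $\Omega$. We obtain a simplicial map $s:E\to K_S$, so $s\pi z$ is a boundary.

Now replace the vertices $v$ of $z$ by $v'=s\pi v$, one at a time. Each replacement changes the current cycle by $([v']-[v])*w$, where $w$ is an $(i-1)$-cycle in $K_{S\cup\{v,v'\}}$. By induction $w$ bounds there, so the change is a boundary in $K_S$. Thus $z$ is homologous to $s\pi z$, and bounds.

*Step 2: varying $S$.* We use [GRW, Corollary 2.9], which says the following. Let $B$ be Hausdorff, let $K_\bullet$ be a semisimplicial set, and let $O_\bullet\subset K_\bullet\times B$ be a degreewise open semisimplicial subspace. If all fibres of $|O_\bullet|\to B$ are $r$-connected, then this map is $(r+1)$-connected.

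There is a homological version: if the fibres have no reduced homology below degree $r$, then $H_i(B,|O_\bullet|)=0$ for $i\le r$. To see this, join fibrewise with $S^0$. This makes the fibres $r$-connected and shifts the relative homology up by one.

For a possibly empty simplex $\tau$ of $K_\emptyset$, let $O^p_\tau\subset X_p$ be the open set of systems $S$ with $\tau\in K_S$. Order $\Omega$ to regard $K_\emptyset$ as a semisimplicial set. By Step 1 and the homological version above, the total complex
$$T_p=\bigoplus_\tau C_*(O^p_\tau)[\dim\tau]$$
has no homology below degree $m-p-1$. It is a bounded below complex of free $\mathbb Z[\mathfrak S_{p+1}]$-modules, so the same holds for $T_p\otimes_{\mathfrak S_{p+1}}\mathrm{sgn}$.

*Step 3: a retraction.* In singular degree $j$, the complex $\tilde C(X)$ is generated by oriented sets of singular $j$-simplices of $X_0$ that form a system at every point of $\Delta^j$. Define $C'$ in the same way, but allow elements of $\Omega$ as a second kind of vertex.

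Filter $C'$ by the number $p+1$ of vertices of the first kind. The quotients are $(T_p\otimes_{\mathfrak S_{p+1}}\mathrm{sgn})[p+1]$, so $C'$ has no homology below degree $m$. Regarding an element of $\Omega$ as a constant singular simplex retracts $C'$ onto $\tilde C(X)$. This proves the claim for $X$.

The claim for $Y$ follows from the spectral sequence
$$H_s(\mathcal M(W);H_t\tilde C(X))\Rightarrow H_{s+t}\tilde C(Y),$$
obtained by filtering by the skeleta of a CW model of $\mathcal M(W)$. ∎

### 4.3. Monodromy

The homology groups of the fibres of (3) form local systems on $F_p/\mathfrak S_{p+1}$.

For $0\le p\le m$, write $W=P\natural W_{m-p,1}$, where $P$ is the manifold of §4.1 with the same $\kappa$ and $\iota$ and with $m(P)=p$. Boundary connected sum gives an $\mathfrak S_{p+1}$-equivariant map over $F_p$,
$$Y_p(P)\times\mathcal M(W_{m-p,1})\to Y_p(W).\tag{4}$$
The fibres of $Y_p(P)\to F_p$ are connected, so their zeroth homology is the constant system $\mathbb Z$. Applying (4) to $H_0\otimes H_j$ gives the following.

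**Lemma 4.2.** *For $\sigma\in X_p(P)$, the monodromy of $F_p/\mathfrak S_{p+1}$ acts trivially on the image of $H_j\mathcal M(W_{m-p,1})\to H_j\mathcal M(W\setminus\sigma)$.*

## 5. Proof of Theorem 1

Call an abelian group *negligible* if some power of $2$ annihilates it. Negligible groups form a Serre class. The homology of a connected space with negligible local coefficients is negligible. We prove a statement that contains Theorem 1.

**Theorem 5.1.** *Let $V\subset W$ be a codimension zero embedding of manifolds of types $(h,b)$ and $(h',b')$. Then $\mathcal H_d(W,V)$ is negligible for $d\le h$.*

*Proof.* Fix $d\ge0$ and assume the theorem in all smaller degrees.

*Step 1: in either case of §4.1, if $m\ge d$ and $a\in X_0(W)$, then $\mathcal H_d(W,W\setminus a)$ is negligible.*

Consider the maps $Y_p\to F_p\times\mathcal M(W)$. For $p=-1$ this is the identity. By Proposition 4.1 and the acyclicity of $\tilde C(F)$, the cone of the induced map on $\tilde C$ has no homology in degrees $\le m$. Filtering it by $p$ gives a first quadrant spectral sequence with
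$$E^1_{0,j}=\mathcal H_j(W,W\setminus a),\qquad E^\infty_{p,j}=0\ \text{ for }p+j\le m.$$
It therefore suffices to show that $E^1_{p,d+1-p}$ is negligible for $1\le p\le d+1$.

By (3) there is a relative Serre spectral sequence
$$H_s(F_p/\mathfrak S_{p+1};G_t\otimes\mathrm{sgn})\Rightarrow E^1_{p,s+t},\qquad G_t=\mathcal H_t(W,W\setminus\sigma).$$
If $p=m+1$, we interpret $\mathcal M(W\setminus\sigma)$ as the empty space.

For $0\le t\le d-p$ we have $t<d$ and $t\le m-p$. So $G_t$ is negligible by (2) and induction. It remains to treat $s=0$ and $t=d+1-p$. There is an exact sequence of local systems
$$H_t\mathcal M(W)\to G_t\to H_{d-p}\mathcal M(W\setminus\sigma).$$
The left system is constant. The right system is zero if $p=d+1$. Otherwise, by induction, the map to it from $H_{d-p}\mathcal M(W_{m-p,1})$ has negligible cokernel. By Lemma 4.2 the image of this map is a constant subsystem.

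Let $\gamma$ be a loop in $F_p/\mathfrak S_{p+1}$ exchanging two points. For some $r$, the operator $2^r(\gamma-1)$ kills the right group. Hence $2^r(\gamma-1)^2$ kills $G_t$. The group $H_0(F_p/\mathfrak S_{p+1};G_t\otimes\mathrm{sgn})$ is a quotient of $G_t$ on which $\gamma$ acts as $-1$. It is therefore killed by $2^{r+2}$. This proves Step 1.

For the rest of the proof we work modulo negligible groups and assume $h\ge d$.

*Step 2: embeddings between manifolds of genus $h$ induce isomorphisms on $H_{\le d}\mathcal M$.*

An embedding of $W_{h,1}$ into its own interior preserves the unimodular intersection form up to sign, so it is a homology equivalence. Its complement is a simply connected $h$-cobordism, hence a collar. It therefore induces an equivalence on $\mathcal M$.

Let $W$ have type $(h,b)$. By Step 1 in case A, applied $b$ times, and by induction in the lower degrees, there is an embedding $j:W_{h,1}\to W$ that is onto on $H_{\le d}\mathcal M$. There is also an embedding $r:W\to W_{h,1}$, since $S^n\times D^n$ embeds in $D^{2n}$. As $r_*j_*$ is an isomorphism, both $j_*$ and $r_*$ are isomorphisms in degrees $\le d$.

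Composing with $r$ gives the same conclusion for every embedding $W_{h,1}\to W$. Precomposing with an embedding $W_{h,1}\to V$ then gives it for every $V\to W$ with $V$ of genus $h$.

*Step 3: increasing the genus.* Consider any embedding $W_{h,1}\to W_{h',1}$. Joining its image to the boundary by an arc gives a splitting $W_{h',1}\cong W_{h,1}\natural N$. By (W1) and the classification, $N\cong W_{h'-h,1}$. Thus the embedding is the standard one, up to isotopy and diffeomorphisms of source and target.

By Step 2, it follows that the map on $H_{\le d}\mathcal M$ induced by any embedding from genus $h$ to genus $h'$ is isomorphic to the standard stabilisation map.

Step 1 in case L, together with induction in the lower degrees, gives an embedding from genus $h$ to genus $h+1$ that is onto in degree $d$ and an isomorphism below degree $d$. So the standard map $W_{h,1}\to W_{h+1,1}$ has this property for all $h\ge d$, and so do composites of these maps. Hence every $V\subset W$ as in the theorem has this property, and $\mathcal H_d(W,V)$ is negligible. ∎

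## 6. Proof of Theorem 2

In this section, chains and homology of moduli spaces have coefficients in $\mathbb F_2$ unless stated otherwise. Bidegrees are (genus, degree).

Model $\mathcal M(W_{g,1})$ by submanifolds of $I^{2n}\times\mathbb R^\infty$ that are standard near the boundary. Then $\mathbf R=\bigsqcup_{g\ge1}\mathcal M(W_{g,1})$ is a nonunital $E_{2n}$-algebra, whose underlying product is boundary connected sum. Let $R=\mathbb F_2\oplus R_+$ be an associative model for its unitalised chains.

We use the following results on cellular $E_k$-algebras from [GKRW1].

* **(E1)** The $E_1$-homology of $\mathbf R$ is the homology of $R_+\otimes^{\mathbb L}_R\mathbb F_2$. If it vanishes for $d<g-1$, then so does the $E_{2n}$-homology. (Corollary 9.17 and Theorems 13.7 and 14.4.)
* **(E2)** Over $\mathbb F_2$, the algebra $\mathbf R$ has a CW $E_{2n}$-model whose cells correspond to a basis of its $E_{2n}$-homology. The associated graded of the skeletal filtration is free on these cells. (Theorem 11.21 and §6.)
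* **(E3)** (F. Cohen; see §16.) The mod $2$ homology of a free unital $E_{2n}$-algebra is polynomial on the classes $Q_{i_1}\cdots Q_{i_r}y$. Here $r\ge0$, $1\le i_1\le\dots\le i_r\le 2n-1$, and $y$ is a basic Lie word in the generators. The bracket has degree $2n-1$, and $Q_i$ sends bidegree $(g,d)$ to $(2g,2d+i)$. Moreover, in any $E_3$-algebra,
$$Q_1(xy)=x^2Q_1y+(Q_1x)y^2.$$

### 6.1. A vanishing line for cells

For odd $n$, Sierra proved the analogue of the next result for a different, $E_{2n-1}$-algebra [S, Theorem C].

**Proposition 6.1.** *For every $n\ge3$, we have $H^{E_{2n}}_{g,d}(\mathbf R)=0$ for $d<g-1$.*

*Proof.* For a right $R$-module $N$, put $\mathsf T(N)=N\otimes_R^{\mathbb L}\mathbb F_2$. Let
$$B=\mathsf T(\mathbb F_2),\qquad M_b=\bigoplus_{g\ge0}C_*\mathcal M(V_{g,b}).$$
Call a graded complex *good in genus $g$* if $H_{g,d}=0$ for $d<g$, and *good* if this holds for all $g$.

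Filtering a module $N$ by genus filters $\mathsf T(N)$ with quotients $N(h)\otimes B$. So if $N$ is good and $B$ is good in genera $\le g$, then $\mathsf T(N)$ is good in genus $g$. If also $N(0)=0$, we only need $B$ to be good in genera $<g$.

In either case of §4.1, the complex $C(Y)=\bigoplus_gC(Y(V_{g,b}))$ is a right $R$-module by boundary connected sum, and $C(Y)\to M_b$ is a module map. Filter $C(Y)$ by $p$, and then by the skeleta of a triangulation of $F_p/\mathfrak S_{p+1}$. The action is fibrewise over $F_p$, so these are filtrations by submodules.

By (3) and (4), an $s$-cell contributes the module
$$\bigoplus_hC_*\mathcal M((P\setminus\sigma)\natural W_{h,1}),$$
shifted by the genus of $P$ and by degree $p+s$. By (2), the filtration quotients are therefore sums of
$$\Sigma^{p+1,\,p+s}M_{b+p+1}\ \text{ in case L},\qquad\Sigma^{p,\,p+s}M_{b+p-1}\ \text{ in case A},\tag{5}$$
with $p,s\ge0$. By Proposition 4.1, the cone of $C(Y)\to M_b$ is good in both cases.

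We show by induction on $g$ that $B$ and all $\mathsf T(M_b)$ are good in genus $g$. This is trivial for $g=0$, so let $g\ge1$.

First use case L with $b=0$. The positive genus part of $M_0$ is equivalent to $R_+$, and the cone $Z$ of the map from $C(Y)$ to it is good, with $Z(0)=0$. So $\mathsf T(Z)$ is good in genus $g$. By (5) and induction, $H_{g,d}\mathsf T(C(Y))=0$ for $d<g-1$. Hence
$$H_{g,d}\mathsf T(R_+)=0\quad\text{for }d<g-1.\tag{6}$$
In positive genus $B\simeq\Sigma^{0,1}\mathsf T(R_+)$, so $B$ is good in genus $g$.

Next, the cone of $R\to M_0$ is concentrated in genus zero, so it is good. Thus $\mathsf T(M_0)$ is good in genus $g$.

For $b\ge1$, use case A and induct on $b$. After applying $\mathsf T$, the terms of (5) with $p=0$ are good in genus $g$ by induction on $b$. Those with $p\ge1$ are good in genus $g$ by induction on $g$. The cone of $C(Y)\to M_b$ also stays good in genus $g$. So $\mathsf T(M_b)$ is good in genus $g$.

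This completes the induction. Now apply (E1) to (6). ∎

### 6.2. First homology

Let $\sigma\in H_{1,0}(R)$ now denote the class of a point, and put $\xi=Q_1\sigma\in H_{2,1}(R)$.

**Lemma 6.2.** *$H_{2,1}(R)=\sigma H_{1,1}(R)+\mathbb F_2\xi$, and $H_{3,1}(R)=\sigma^2H_{1,1}(R)$.*

*Proof.* Let $\Gamma_g=\pi_0\mathrm{Diff}_\partial(W_{g,1})$ and $G_g=\mathrm{Aut}(\mathsf H^g)$. By Kreck [Kre], the map $\Gamma_g\to G_g$ is onto. Modulo the image of $\Gamma_0$, its kernel is the $G_g$-module $\mathrm{Hom}(\mathsf H^g,A)$, for an abelian group $A$ depending only on $n$.

For $g\ge2$ the coinvariants of this module vanish, already for the subgroup $GL_g(\mathbb Z)\subset G_g$. Therefore
$$\mathrm{coker}(\Gamma_1^{ab}\to\Gamma_g^{ab})\cong\mathrm{coker}(G_1^{ab}\to G_g^{ab})\qquad(g\ge2).$$

We claim that $G_1$ and $GL_g(\mathbb Z)$ generate $G_g$. For $g\ge2$ the complex $L(\mathsf H^g)$ is connected, and $G_g$ is transitive on its vertices and on its ordered edges. So $G_g$ is generated by the stabiliser of $e_1$ and the swap of the first two summands.

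The stabiliser is $N\rtimes G_{g-1}$, where $N$ acts trivially on $e_1^\perp/e_1$. The homomorphism $N\to e_1^\perp/e_1$ given by $\theta\mapsto\theta f_1-f_1$ has kernel contained in $G_1$. Elementary matrices realise each $f_j$ with $j\ge2$. Their conjugates by the copy of $G_1$ on the $j$th summand realise $e_j$. The claim follows by induction on $g$.

The abelianisation of $GL_3(\mathbb Z)$ is generated by $GL_1(\mathbb Z)$. That of $GL_2(\mathbb Z)$ is generated by $GL_1(\mathbb Z)$ and the swap. Finally, $\xi$ is represented by the loop exchanging two copies of $W_{1,1}$, which maps to the swap in $G_2$. ∎

### 6.3. End of the proof

In genus two, the derived $E_{2n}$-indecomposables are the cofibre of the structure map
$$\mathcal C_{2n}(2)\times_{\mathfrak S_2}\mathbf R(1)^2\to\mathbf R(2),$$
where $\mathcal C_{2n}$ is the little cubes operad. This map is an isomorphism on $H_0$, and is onto on $H_1$ by Lemma 6.2. So $H^{E_{2n}}_{2,1}(\mathbf R)=0$. Together with Proposition 6.1, this shows that every cell in (E2) other than $\sigma$ satisfies $3d\ge2g$.

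Let $R/\sigma$ be the cone of left multiplication by $\sigma$. It is a right $R$-module. Let $R/(\sigma,\xi)$ be the cone of right multiplication on it by a cycle representing $\xi$.

In the CW model both $\sigma$ and $\xi$ come from the zero-skeleton. The skeletal filtration therefore gives a spectral sequence converging to $H(R/(\sigma,\xi))$. Its first page is the polynomial algebra of (E3) with the generators $\sigma$ and $Q_1\sigma$ removed. All remaining generators satisfy $3d\ge2g$, for the following reasons.

* This holds for the cells other than $\sigma$.
* A bracket of $r\ge2$ cells has $d\ge g-r+(r-1)(2n-1)\ge g$.
* The classes $Q_i\sigma$ with $i\ge2$ have bidegree $(2,i)$, and $Q_1Q_1\sigma$ has bidegree $(4,3)$.
* Applying an operation $Q_i$ does not decrease $d/g$.

Hence $H_{g,d}(R/(\sigma,\xi))=0$ for $3d<2g$. In this range the map
$$\cdot\,\xi:H_{g-2,d-1}(R/\sigma)\to H_{g,d}(R/\sigma)$$
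is onto. Applying this three times shows that
$$\cdot\,\xi^3:H_{g-6,d-3}(R/\sigma)\to H_{g,d}(R/\sigma)\quad\text{is onto for }3d\le2g-3.\tag{7}$$

By Lemma 6.2, $\sigma\xi=\sigma^2t$ for some $t\in H_{1,1}(R)$. Apply $Q_1$. The Cartan formula in (E3) gives $Q_1(\sigma^2)=0$, and then
$$\xi^3+\sigma^2Q_1\xi=\sigma^4Q_1t.$$
So $\xi^3$ is divisible by $\sigma^2$.

The ring $H(R)$ is commutative, and $H(R/\sigma)$ is an extension of two $H(R)$-modules killed by $\sigma$, namely the kernel and cokernel of $\sigma$ on $H(R)$. Thus $\sigma^2$, and hence $\xi^3$, acts as zero on $H(R/\sigma)$. By (7),
$$H_d(\mathcal M(W_{g,1}),\mathcal M(W_{g-1,1});\mathbb F_2)=0\quad\text{for }3d\le2g-3.$$

By the universal coefficient theorem, the integral group $\mathcal H_d(W_{g,1},W_{g-1,1})$ is $2$-divisible in this range. The range is contained in $d\le g-1$, so by Theorem 1 the group is also annihilated by a power of $2$. It is therefore zero. This proves Theorem 2. ∎
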